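\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,bm}
\usepackage{booktabs,enumitem,geometry}
\usepackage{algorithm,algorithmic}
\usepackage[numbers,sort&compress]{natbib}
\usepackage{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Polar}{Polar}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\KL}{KL}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\def\algname{SPECTRA}

\title{Incremental Aggregation for One-Pass Eigenspace Computation\\ on Adversarial Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

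\begin{document}
\maketitle

\begin{abstract}
We study principal component analysis of a matrix whose rows in $\R^d$ arrive once, in an adversarial order, when memory is nearly linear in $d$. Guarantees governed by the eigenvalue $\lambda_{k+1}$, instead of the whole spectral tail, have been known only for rank $k=1$, and it has been open whether a constant ratio $R=\lambda_k/\lambda_{k+1}$ suffices. In this paper, we give a one-pass method for every rank, based on aggregating stale component gradients without transport. It uses $\widetilde{\mathcal O}(dk)$ bits and approximates the covariance matrix within $\mathcal O(\log^2d)\lambda_{k+1}$ in spectral norm, with no gap assumption. When $R\gtrsim\log^2d$, it recovers the leading eigenspace with squared sine error $\mathcal O(\log^2d/R^2)$, which improves the previous bound $\mathcal O(\log d/R)$ already for $k=1$. Conversely, we prove that every algorithm with $d^{2-\Omega(1)}$ bits needs $R=\Omega(\log d)$ and has error $\Omega(\log d/R^2)$. Thus a constant ratio requires quadratic memory, and the optimal error is $R^{-2}$ up to logarithmic factors.
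\end{abstract}

\section{Introduction}

We study the computation of a leading eigenspace from a single pass over the data. The rows $\bm x_1,\ldots,\bm x_n\in\R^d$ of a matrix $\bm X$ arrive in an arbitrary order, and the covariance matrix is the finite sum
\[
\bm A\coloneqq\bm X^\top\bm X=\sum_{t=1}^n\bm A_t,\qquad \bm A_t\coloneqq\bm x_t\bm x_t^\top,
\]
with eigenvalues $\lambda_1\ge\cdots\ge\lambda_d$. Storing $\bm A$ takes $\Theta(d^2)$ numbers, while a $k$-dimensional subspace takes only $dk$. With memory close to the latter, we seek a matrix $\widehat{\bm W}\in\R^{d\times k}$ with orthonormal columns such that
\begin{align}
\|\bm X-\bm X\widehat{\bm W}\widehat{\bm W}^\top\|_2^2\le\kappa\,\lambda_{k+1}
\label{eq:goal}
\end{align}
for a small factor $\kappa$. If the \emph{spectral ratio} $R\coloneqq\lambda_k/\lambda_{k+1}$ is large, we also want a small largest principal angle $\theta_k$ between $\widehat{\bm W}$ and the leading-$k$ eigenspace.

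The task is well understood under stronger forms of access. For independent samples, Oja's method \citep{oja} has nearly optimal guarantees \citep{allenzhu,huang,gu}. With $\mathcal O(\log d)$ passes, randomized subspace iteration attains \eqref{eq:goal} with constant $\kappa$ \citep{hmt}. For one pass in arbitrary order, the standard tool is Frequent Directions \citep{liberty,ghashami}. With $2k$ stored rows, its covariance error is at most $k^{-1}\sum_{i>k}\lambda_i$. On a flat spectral tail, this only gives $\kappa=\mathcal O(d/k)$.

Price and Xun \citep{pricexun} asked how large $R$ must be for the leading eigenvector to be computable in $\widetilde{\mathcal O}(d)$ space. They showed that mergeable summaries need $R=\widetilde\Omega(\sqrt d)$, whereas a variant of Oja's method attains $\sin^2\theta_1=\mathcal O(\log d/R)$ once $R\gtrsim\log n\log d$. They also showed that error below $c/R^2$ requires $\Omega(d^2/R^3)$ bits. Kacham and Woodruff \citep{kacham} lowered the sufficient ratio to $\mathcal O(\log^2d)$, handled constant ratios on randomly ordered streams with few heavy rows, and gave an instance with $R\asymp\log d/\log\log d$ on which Oja's method fails for every fixed stepsize.

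One ingredient of our method also appears in asynchronous optimization. Wang, Hu, and Wai \citep{whw} compute a leading-$k$ eigenspace from component gradients evaluated at different past iterates. They add these stale gradients as ambient matrices, without transporting them to the current iterate, and restore orthonormality by a polar step. This suits a stream, where each component is seen at one iterate and then disappears. Their analysis, however, needs every component to be refreshed repeatedly, and its stepsize shrinks with the staleness.

\paragraph{Theoretical gap.}
The results above leave three questions open for one pass in arbitrary order. First, is there a guarantee for $k>1$ with a polylogarithmic factor or ratio? The available one treats a single eigenvector. A block result must also tolerate an unbounded $\lambda_1/\lambda_k$, which makes inexact deflation unreliable. Second, does a sufficiently large constant ratio allow a constant correlation with the leading eigenvector? The known obstructions concern either particular algorithms or high accuracy. Third, does the optimal error decay as $R^{-1}$ or as $R^{-2}$?

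\subsection{Our Contributions}
We answer all three questions. The upper bounds are attained by {\algname} (\textbf{SPEC}tral sketching by \textbf{T}ransport-free \textbf{R}esidual \textbf{A}ggregation).

\begin{enumerate}[label=$\bullet$,leftmargin=12pt,topsep=0pt]
\item \emph{A one-pass spectral sketch at every rank.}
For any tolerance $\varepsilon\in(0,1)$ and rows of norm at most one, the method stores $\mathcal O(dk\log^3d\,\log(2n/\varepsilon))$ numbers and returns a matrix $\bm B$ such that, with high probability,
\[
\bm 0\preceq\bm A-\bm B^\top\bm B\preceq\max\{\mathcal O(\log^2d)\,\lambda_{k+1},\,\varepsilon\}\,\bm I.
\]
The factor does not depend on $k$, $n$, or $\lambda_1/\lambda_k$, and $\lambda_{k+1}$ need not be known.

\item \emph{Quadratic decay of the angular error.}
If $R\gtrsim\log^2d$, the leading eigenspace of the sketch satisfies $\sin^2\theta_k=\mathcal O(\log^2d/R^2)$.

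\item \emph{Lower bounds for all algorithms.}
Any algorithm that keeps $S$ bits can be forced to return an almost orthogonal direction at a ratio of order $\ell=\ln(d^2/S)$. Equivalently, ratio $R$ requires $d^2e^{-\mathcal O(R)}$ bits. At larger ratios, the error is $\Omega(\ell/R^2)$.
\end{enumerate}
For $k\le d^{1-\Omega(1)}$, the best factor $\kappa$ and the threshold ratio therefore both lie between $\log d$ and $\log^2d$, up to constants. We do not determine the exact power of the logarithm.

\begin{table}[t]
\centering\small
\caption{Guarantees for arbitrary row order with $\widetilde{\mathcal O}(dk)$ memory. Constants and inverse-polynomial additive terms are suppressed. The error for Frequent Directions follows from the proof of Corollary~\ref{cor:angle}. The last row assumes $k\le d^{1-\Omega(1)}$.}
\label{tab}
\vspace{0.5em}
\begin{tabular}{@{}lcccc@{}}
\toprule
Method & \emph{Rank} & \emph{Passes} & \emph{Ratio $R$} & \emph{Error $\sin^2\theta_k$}\\
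\midrule
Subspace iteration \citep{hmt} & any $k$ & $\log d$ & constant & $1/\mathrm{poly}(d)$\\
Frequent Directions \citep{ghashami} & any $k$ & 1 & $d/k$ & $d/(kR^2)$\\
Oja, analyzed in \citep{pricexun} & $k=1$ & 1 & $\log n\log d$ & $\log d/R$\\
Oja, analyzed in \citep{kacham} & $k=1$ & 1 & $\log^2d$ & $\log d/R$\\
\midrule
{\algname} (this paper) & any $k$ & 1 & $\log^2d$ & $\log^2d/R^2$\\
Lower bound (this paper) & any $k$ & 1 & $\log d$ & $\log d/R^2$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Comparison with related work.}
Table~\ref{tab} summarizes the guarantees. Online PCA with spectral bounds \citep{karnin} is also related, but it stores the covariance matrix or a sketch with Frobenius-type error. Several of our tools are classical. Each filter stage below is a midpoint form of the least-mean-squares rule \citep{widrow}, and its one-stage energy bound is in the spirit of \citep{hassibi}. Random range finding is taken from \citep{hmt}, its one-pass version with a fixed test matrix appears in \citep{yu}, and row-wise Givens updating is from \citep{gentleman}. The logarithmic cost of triangular truncation goes back to \citep{kwapien}, and a related dyadic estimate underlies \citep{pricexun,kacham}. On the lower-bound side, subspace instances yield quadratic memory bounds for linear prediction in \citep{dagan}, and geometric growth of information gives query lower bounds for PCA in \citep{simchowitz}. To our knowledge, the filter cascade and the use of an affine isoperimetric inequality for a memory bound are new.

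\subsection{Notation and Preliminaries}

\paragraph{Basic notation.}
Singular values $\sigma_1\ge\sigma_2\ge\cdots$ are extended by zeros, and $\widetilde{\mathcal O}$ hides powers of $\log(nd/\varepsilon)$. For a symmetric matrix $\bm K$, let $\mathcal T(\bm K)$ be its strictly lower triangular part plus half of its diagonal. Then
\begin{align}
\mathcal T(\bm K)+\mathcal T(\bm K)^\top=\bm K,\qquad\|\mathcal T(\bm K)\|_F^2\le\tfrac12\|\bm K\|_F^2.
\label{eq:trunc}
\end{align}
If $\bm G\in\R^{a\times b}$ has independent standard Gaussian entries and $a\ge b$, each of the bounds
\begin{align}
\sigma_1(\bm G)\le\sqrt a+\sqrt b+\tau,\qquad\sigma_b(\bm G)\ge\sqrt a-\sqrt b-\tau
\label{eq:gauss}
\end{align}
fails with probability at most $e^{-\tau^2/2}$ \citep{davidson}. Relative entropy $\KL$ and mutual information $I$ are measured in nats. We use the Donsker--Varadhan formula $\KL(P\|P')=\sup_f\{\E_Pf-\ln\E_{P'}e^f\}$, where $f$ ranges over bounded measurable functions.

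\paragraph{Grassmann geometry.}
Let $\St(d,k)$ denote the $d\times k$ matrices with orthonormal columns and $\Gr(d,k)$ the $k$-dimensional subspaces of $\R^d$. For $\bm Z$ of full column rank, set $\Polar(\bm Z)\coloneqq\bm Z(\bm Z^\top\bm Z)^{-1/2}$. Let $\bm W^*$ hold the leading $k$ eigenvectors of $\bm A$ and $\bm W^*_\perp$ the others, so that $\sin\theta_k=\|(\bm W^*_\perp)^\top\widehat{\bm W}\|_2$.

We need the inequality of Busemann and Straus \citep{busemann} and Grinberg \citep{grinberg}, in the form given by Gardner \citep{gardner}. For $1\le q<N$, a bounded Borel set $\mathcal K\subset\R^N$, and a uniformly random $\mathcal V\in\Gr(N,q)$,
\begin{align}
\E\left(\frac{\vol_q(\mathcal K\cap\mathcal V)}{\omega_q}\right)^{N}\le\left(\frac{\vol_N(\mathcal K)}{\omega_N}\right)^{q},
\label{eq:bsg}
\end{align}
where $\omega_j$ is the volume of the unit ball in $\R^j$.

\section{The {\algname} Method}

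Let $F_t(\bm W)\coloneqq-\tr(\bm W^\top\bm A_t\bm W)$. Suppose that row $t$ meets an iterate $\bar{\bm W}^t\in\R^{d\times m}$, and let $\bm Z$ have rows $\bm x_t^\top\bar{\bm W}^t$. The ambient aggregate of the stale Euclidean gradients is then
\begin{align}
\bm G\coloneqq-\frac12\sum_{t=1}^n\nabla F_t(\bar{\bm W}^t)=\sum_{t=1}^n\bm A_t\bar{\bm W}^t=\bm X^\top\bm Z.
\label{eq:agg}
\end{align}

\subsection{Design Principles}

As in \citep{whw}, the terms of \eqref{eq:agg} are never transported. Here their staleness can be as long as the stream, so $\bm G$ need not resemble a gradient at any single point. We use it differently. When $\bm Z$ has full column rank,
\[
(\bm Z^\top\bm Z)^{-1/2}\bm G^\top=\Polar(\bm Z)^\top\bm X.
\]
Thus, after a polar normalization in $\R^n$, the stale aggregate is an exact orthogonal compression of the data. Staleness affects only the subspace $\spn(\bm Z)$ onto which we compress.

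This subspace should capture the large singular directions of $\bm X$. Subspace iteration would take $\bm Z=(\bm X\bm X^\top)^h\bm X\bm\Omega$ for a random $\bm\Omega$, at the cost of $h$ further passes. We replace $\bm X\bm X^\top$ by a \emph{lower triangular} matrix $\bm Q$, the prediction operator of an online regression. All powers of $\bm Q$ can be applied in the same pass, by training each regression on the predictions of the preceding one.

One such cascade is only asked to halve the squared norm of the data. The part of $\bm X$ that it misses is emitted as a new stream, and the next level treats that stream in the same way. This removes any dependence on $\lambda_1/\lambda_k$ from the approximation factor.

\subsection{Algorithmic Construction}

Given $1\le k<d$ and $\varepsilon\in(0,1)$, define
\begin{gather*}
h\coloneqq\lceil\log_2(32d)\rceil,\qquad\alpha\coloneqq32h^2,\qquad p\coloneqq512h^2k,\qquad m\coloneqq32p,\\
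J\coloneqq\lceil\log_2(n/\varepsilon)\rceil,\qquad\Delta_j\coloneqq n2^{-j},\qquad\eta_j\coloneqq4h/\Delta_j.
\end{gather*}
If $m>d$, the matrix $\bm A$ fits in the memory budget and we simply store it. We assume $m\le d$ from now on.

A \emph{stage} with stepsize $\eta$ holds a matrix $\bm W\in\R^{d\times m}$, initially zero. On receiving a row $\bm x$ and a target $\bm z\in\R^m$, it performs
\begin{align}
\bm e\leftarrow\frac{\bm z-\bm W^\top\bm x}{1+\eta\|\bm x\|_2^2/2},\qquad
\bm W\leftarrow\bm W+\eta\,\bm x\bm e^\top,\qquad
\bm z\leftarrow\bm z-\bm e.
\label{eq:stage}
\end{align}
The new $\bm z$ equals $\bar{\bm W}^\top\bm x$, where $\bar{\bm W}$ is the average of the old and new iterates.

A \emph{level} passes the target $\bm\Omega^\top\bm x$ through $h$ stages. It keeps the aggregate \eqref{eq:agg} in factored form, as an upper triangular $\bm U\in\R^{m\times m}$ and a matrix $\bm B\in\R^{m\times d}$, both initially zero. Given the output $\bm z$ of the last stage, it applies $m$ Givens rotations from the left to obtain
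\begin{align}
\begin{bmatrix}\bm U&\bm B\\\bm z^\top&\bm x^\top\end{bmatrix}
\;\longmapsto\;
\begin{bmatrix}\bm U_{\rm new}&\bm B_{\rm new}\\\bm0&(\bm x')^\top\end{bmatrix}.
\label{eq:givens}
\end{align}
This maintains $\bm U^\top\bm U=\bm Z^\top\bm Z$ and $\bm B^\top\bm U=\bm G$. The leftover $\bm x'$ is the next row of the \emph{residual stream}. Algorithm~\ref{alg} chains $J$ levels.

\begin{algorithm}[t]
\caption{{\algname} for One-Pass Eigenspace Computation}
\label{alg}
\begin{algorithmic}[1]
\STATE \textbf{Input:} rank $k$, stream length $n$, tolerance $\varepsilon$
\STATE \textbf{Initialization:} for $j=0,\ldots,J-1$, draw an independent standard Gaussian $\bm\Omega_j\in\R^{d\times m}$ and set $\bm W_{j,1},\ldots,\bm W_{j,h},\bm U_j,\bm B_j$ to zero
\FOR{$t=1,\ldots,n$}
\STATE $\bm x\leftarrow\bm x_t$
\FOR{$j=0,\ldots,J-1$}
\STATE $\bm z\leftarrow\bm\Omega_j^\top\bm x$
\STATE For $s=1,\ldots,h$, update $(\bm W_{j,s},\bm z)$ by \eqref{eq:stage} with $\eta=\eta_j$
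\STATE Update $(\bm U_j,\bm B_j)$ by \eqref{eq:givens} and set $\bm x\leftarrow\bm x'$
\ENDFOR
\ENDFOR
\STATE \textbf{Output:} the vertical stack $\bm B$ of $\bm B_0,\ldots,\bm B_{J-1}$, and its leading $k$ right singular vectors $\widehat{\bm W}$
\end{algorithmic}
\end{algorithm}

\paragraph{Streaming implementation.}
A residual row is consumed as soon as it is produced, so no stream is stored. Each level holds $h+2$ matrices with $dm$ entries and one with $m^2$ entries. The memory and the arithmetic per row are both $\mathcal O(Jhdm)=\mathcal O(dk\log^3d\,\log(2n/\varepsilon))$.

\section{Theoretical Analysis}

We state the guarantees and the lower bounds here. All proofs are in the Appendix.

\paragraph{Roadmap of the analysis.}
We first show that the cascade changes $\bm X$ little in spectral norm and yet has very small singular values beyond index $2p$. A random sketch of the filtered data therefore captures the large directions of $\bm X$, and one level halves the squared norm. The residual covariance never increases, so the hypothesis behind this contraction passes from each level to the next. For the lower bounds, we hide one fixed vector in a random walk of subspaces and show that each step multiplies the information about it by only a constant.

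\begin{assumption}\label{as:stream}
The stream is fixed before the algorithm draws its random bits, an upper bound $n$ on its length is known, and $\|\bm x_t\|_2\le1$ for all $t$.
\end{assumption}

\subsection{Filter Geometry}\label{sec:filter}

Consider one level with an arbitrary input stream $\bm X\in\R^{n\times d}$ and stepsize $\eta>0$. Set
\[
\bm L\coloneqq\mathcal T(\bm X\bm X^\top),\qquad\bm H\coloneqq(\bm I+\eta\bm L)^{-1},\qquad\bm Q\coloneqq\bm I-\bm H=\eta\bm L\bm H.
\]
The inverse exists because $\bm L$ is triangular with nonnegative diagonal.

\begin{lemma}[Energy bound for the cascade]\label{lem:energy}
The outputs of the last stage are the rows of $\bm Z=\bm Q^h\bm X\bm\Omega$. Moreover, $\|\bm Q\|_2\le1$, $\|\bm H\|_2\le1$, and
\[
\|\bm X-\bm Q^h\bm X\|_2^2\le h/\eta.
\]
\end{lemma}

The right-hand side does not involve the data. It is also linear in $h$, whereas the triangle inequality over the stages would give $h^2$.

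\begin{lemma}[Spectral decay of the cascade]\label{lem:decay}
Suppose that
\begin{align}
\|\bm X\|_2^2\le\Delta,\qquad\sigma_{k+1}^2(\bm X)\le\Delta/\alpha,\qquad\eta=4h/\Delta.
\label{eq:basin}
\end{align}
Then $\sigma_{2p}(\bm Q^h)\le2^{-h}$.
\end{lemma}

\subsection{One-Level Analysis}\label{sec:level}

Let $\bm X'$ be the residual stream of the level, and let $\bm B$ be its final stored block.

\begin{lemma}[Residual invariance]\label{lem:residual}
It holds that $\bm X^\top\bm X=\bm B^\top\bm B+(\bm X')^\top\bm X'$, and $\|\bm X'\|_2\le\|\bm X-\bm Z\bm T\|_2$ for every $\bm T\in\R^{m\times d}$.
\end{lemma}

In particular, $\sigma_i(\bm X')\le\sigma_i(\bm X)$ for every $i$, whatever the stepsize. This plays the role of basin invariance in \citep{whw}: it preserves the tail bound needed by the next contraction. It also makes a badly tuned level harmless.

\begin{proposition}[One-level contraction]\label{prop:level}
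If \eqref{eq:basin} holds and $\bm\Omega$ is independent of $\bm X$, then $\|\bm X'\|_2\le\frac58\sqrt\Delta<\sqrt{\Delta/2}$ with probability at least $1-2e^{-p}$.
\end{proposition}

\subsection{Spectral and Angular Guarantees}\label{sec:upper}

Applying Proposition~\ref{prop:level} level by level gives the main upper bound.

\begin{theorem}[One-pass spectral sketch]\label{thm:upper}
Let Assumption~\ref{as:stream} hold and set $\xi\coloneqq\max\{\alpha\lambda_{k+1},\varepsilon\}$, where $\alpha=32\lceil\log_2(32d)\rceil^2$. With probability at least $1-2Je^{-p}$, the output of Algorithm~\ref{alg} satisfies
\[
\bm0\preceq\bm A-\bm B^\top\bm B\preceq\xi\bm I
\qquad\text{and}\qquad
\|\bm X-\bm X\widehat{\bm W}\widehat{\bm W}^\top\|_2^2\le\lambda_{k+1}+\xi.
\]
\end{theorem}

The error matrix is dominated both by $\xi\bm I$ and by $\bm A$. Using the two bounds together saves a factor $\alpha$ over a direct application of the Davis--Kahan theorem \citep{davis}.

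\begin{corollary}[Eigenspace recovery]\label{cor:angle}
Suppose also that $R\ge2(\alpha+1)$ and $\varepsilon\le\alpha\lambda_{k+1}$. On the event of Theorem~\ref{thm:upper},
\[
\sin^2\theta_k\le\frac{4\alpha}{R^2}=\mathcal O\!\left(\frac{\log^2d}{R^2}\right).
\]
\end{corollary}

The lower bounds count bits, so we check that the method does not rely on exact storage.

\begin{proposition}[Finite precision]\label{prop:bits}
Suppose that all stored entries are rounded to multiples of $\rho=(\varepsilon/(nd))^C$, initially and after each row, for a sufficiently large absolute constant $C$. With probability at least $1-2Je^{-p}$, every entry takes $\mathcal O(\log(nd/\varepsilon))$ bits, and there is a matrix $\widetilde{\bm A}$ with $\|\widetilde{\bm A}-\bm A\|_2\le\varepsilon$ and $\bm0\preceq\widetilde{\bm A}-\bm B^\top\bm B\preceq(\alpha\lambda_{k+1}+\varepsilon)\bm I$.
\end{proposition}

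\subsection{Memory Lower Bounds}\label{sec:lower}

An \emph{$S$-bit algorithm}, with $S\ge1$, carries one of at most $2^S$ states from each row to the next and computes $\widehat{\bm W}\in\St(d,k)$ from its final state. Computation, random bits, and the index of the current row are free.

\subsubsection{A Walk with a Hidden Fixed Vector}

Fix a dimension $D$ and a length $r$, and suppose that $q\coloneqq\lfloor D/(10^4r)\rfloor\ge2$. Draw a uniform unit vector $\bm v\in\R^D$ and a uniform $\mathcal V_1\in\Gr(D,q)$ containing it. For $i=1,\ldots,r-1$, use fresh randomness to draw, each uniformly subject to the stated constraint,
\begin{align}
\mathcal F_i\in\Gr(D,100q)\ \text{ with }\ \mathcal F_i\supset\mathcal V_i,
\qquad
\mathcal V_{i+1}\in\Gr(D,q)\ \text{ with }\ \bm v\in\mathcal V_{i+1}\subset\mathcal F_i.
\label{eq:walk}
\end{align}
Block $i$ of the stream is an orthonormal basis of $\mathcal V_i$, chosen as a measurable function of $\mathcal V_i$ alone. No single block distinguishes $\bm v$ from its other directions, but those directions drift away within a few steps.

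\begin{lemma}[Spectrum of the walk]\label{lem:spectrum}
The covariance matrix of the $r$ blocks is $r\bm v\bm v^\top+\bm E$, where $\bm E\succeq\bm0$ and $\bm E\bm v=\bm0$. With probability at least $1-5re^{-q/2}$, one has $\|\bm E\|_2\le36$.
\end{lemma}

The next inequality is the entropic dual of \eqref{eq:bsg}. It discounts information about a subspace by the dimension of that subspace.

\begin{lemma}[Information about a vector in a subspace]\label{lem:info}
Let $\mathcal V$ be uniform in $\Gr(N,q)$ with $q<N$, and let $\bm v$ be a uniform unit vector in $\mathcal V$. Every finite-valued random variable $M$ satisfies
\[
I(\bm v;M)\le\frac Nq\,I(\bm v;M\mid\mathcal V)+\frac1q\,I(\mathcal V;M).
\]
\end{lemma}

We apply this lemma inside $\mathcal F_i$, where the dimension ratio is $100$. Independent subspaces through $\bm v$ would instead have the ratio $D/q\asymp r$, which would lose a factor $\log\log d$ in the final bound.

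\begin{proposition}[Geometric growth of information]\label{prop:growth}
Let $M_i$ be the state of a deterministic $S$-bit algorithm after block $i$. Then $I(\bm v;M_r\mid\mathcal V_r)\le100^rS/q$.
\end{proposition}

\subsubsection{Threshold and Error Lower Bounds}

\begin{theorem}[Limits of one-pass eigenspace computation]\label{thm:lower}
There are absolute constants $\ell_0,c>0$ with the following property. Let $1\le k\le d/2$ and $\ell\coloneqq\ln(d^2/S)\ge\ell_0$, and consider any randomized $S$-bit algorithm.

i) There is a stream of $\mathcal O(d+k\ell)$ unit vectors with spectral ratio at least $\ell/400$ on which, with probability at least $0.9$,
\[
\cos^2\theta_k\le(S/d^2)^{1/4}.
\]

ii) For every $R\ge2$, there is a stream of $\mathcal O(d+k(\ell+R))$ unit vectors with spectral ratio at least $R$ on which, with probability at least $0.9$,
\[
\sin^2\theta_k\ge\frac{c\,\ell}{(\ell+R)^2}.
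\]
\end{theorem}

Since $\bm A\succeq\lambda_k\bm W^*(\bm W^*)^\top$, the left-hand side of \eqref{eq:goal} is at least $\lambda_k\sin^2\theta_k$. Part i) therefore also bounds the approximation factor.

\begin{corollary}[A logarithmic factor is necessary]
Under the conditions of Theorem~\ref{thm:lower}, an algorithm that attains \eqref{eq:goal} on every stream with probability at least $1/2$ has $\kappa=\Omega(\ln(d^2/S))$. In particular, a constant factor requires $\Omega(d^2)$ bits.
\end{corollary}

\begin{remark}[Rounded inputs]
The information bounds use only that each block is a function of its subspace. They remain valid when the rows are rounded to $\mathcal O(\log(dR))$ bits per entry, with $R=2$ in part i). Such rounding changes $\bm A$ by at most $(dR)^{-10}$ in norm, while the eigengap of the instances exceeds one. Hence Theorem~\ref{thm:lower} holds for rounded rows as well, with adjusted constants.
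\end{remark}

\section{Conclusion}

A transport-free aggregate of stale gradients, driven by a cascade of online regressions, gives a one-pass spectral approximation at every rank in $\widetilde{\mathcal O}(dk)$ memory. A random walk on the Grassmannian shows that the approximation factor and the spectral ratio must grow at least logarithmically, and that the angular error $R^{-2}$ is optimal up to logarithms. One factor of $\log d$ separates the bounds; it enters through triangular truncation, and we do not know whether it can be removed. The constants have not been optimized, and we have not tested the method numerically.

\appendix

\section{Proofs of Results in Section~\ref{sec:filter}}

We begin with a bound on triangular truncation that depends on the rank of a matrix and not on its size.

\begin{lemma}[Triangular truncation]\label{lem:trunc}
If $\bm K\succeq\bm0$ has rank at most $d$, then $\|\mathcal T(\bm K)\|_2\le h\|\bm K\|_2$.
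\end{lemma}

\begin{proof}
Normalize so that $\|\bm K\|_2=1$. Then $\tr\bm K\le d$, and each diagonal entry is at most one. Scan the indices in order, closing a group as soon as its diagonal entries sum to at least one. This produces at most $d+1\le2^h$ consecutive groups, each of trace less than two.

The entries of $\mathcal T(\bm K)$ within groups form a block diagonal matrix. The Frobenius norm of a positive semidefinite matrix is at most its trace, so by \eqref{eq:trunc} this part has norm at most $\sqrt2$.

Place the groups, in order, at the leaves of a binary tree of depth $h$. Associate with each internal node the submatrix whose rows lie under its right child and whose columns lie under its left child. These submatrices partition the remaining entries of $\mathcal T(\bm K)$. Each avoids the diagonal, so it is also a submatrix of $\bm K-\bm I/2$ and has norm at most $1/2$. Nodes of equal depth use disjoint rows and disjoint columns, so each depth contributes at most $1/2$. Since $h\ge5$, the total is at most $\sqrt2+h/2\le h$.
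\end{proof}

\subsection{Proof of Lemma~\ref{lem:energy}}
\begin{proof}
Let $\bm z_t$ be the target received by a stage at time $t$, and let $\bm e_t$ be the vector computed in \eqref{eq:stage}. The iterate before this update is $\eta\sum_{s<t}\bm x_s\bm e_s^\top$. Hence
\[
\bm z_t=\bm e_t+\eta\Big(\sum_{s<t}\langle\bm x_t,\bm x_s\rangle\bm e_s+\tfrac12\|\bm x_t\|_2^2\,\bm e_t\Big).
\]
The matrix of errors is therefore $\bm H$ times the matrix of targets, and the stage multiplies its targets by $\bm I-\bm H=\bm Q$. The first targets are $\bm X\bm\Omega$, which gives $\bm Z=\bm Q^h\bm X\bm\Omega$.

Set $\bm C\coloneqq\bm I-2\bm H$. By \eqref{eq:trunc}, we have $\bm H+\bm H^\top=\bm H(2\bm I+\eta\bm X\bm X^\top)\bm H^\top$, and so
\begin{align}
\bm I-\bm C\bm C^\top=2(\bm H+\bm H^\top)-4\bm H\bm H^\top=2\eta\,\bm H\bm X\bm X^\top\bm H^\top.
\label{eq:cayley}
\end{align}
Thus $\|\bm C\|_2\le1$, and the same bound holds for $\bm Q=(\bm I+\bm C)/2$ and $\bm H=(\bm I-\bm C)/2$. Multiply \eqref{eq:cayley} by $\bm C^i$ on the left and by its transpose on the right, and sum over $0\le i<j$. The sum telescopes, so every unit vector $\bm u$ satisfies
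\[
2\eta\sum_{i<j}\|\bm u^\top\bm C^i\bm H\bm X\|_2^2=1-\|\bm u^\top\bm C^j\|_2^2\le1.
\]
Since $\bm I-\bm C^j=2\sum_{i<j}\bm C^i\bm H$, the Cauchy--Schwarz inequality gives $\|(\bm I-\bm C^j)\bm X\|_2\le\sqrt{2j/\eta}$. The binomial expansion of $\bm Q^h$ and concavity of the square root now yield
\[
\|(\bm I-\bm Q^h)\bm X\|_2\le\sum_{j=0}^h2^{-h}\binom hj\sqrt{2j/\eta}\le\sqrt{h/\eta}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:decay}}
\begin{proof}
We may assume $2p\le n$. Write $\bm X\bm X^\top=\bm K_1+\bm K_2$, where $\bm K_1$ consists of the leading $k$ terms of the eigendecomposition. Then $\|\bm K_1\|_F^2\le k\Delta^2$, and $\bm K_2\succeq\bm0$ has rank at most $d$ and norm at most $\Delta/\alpha$. By \eqref{eq:trunc} and Lemma~\ref{lem:trunc},
\[
\eta\,\sigma_p(\mathcal T(\bm K_1))\le\frac{\eta\|\mathcal T(\bm K_1)\|_F}{\sqrt p}\le4h\sqrt{\frac k{2p}}=\frac18,
\qquad
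\eta\|\mathcal T(\bm K_2)\|_2\le\frac{4h^2}\alpha=\frac18.
\]
Because $\bm Q=\eta\bm L\bm H$ and $\|\bm H\|_2\le1$, it follows that $\sigma_p(\bm Q)\le1/4$.

The product of the leading $2p$ singular values of a matrix is the norm of its $2p$-th exterior power, and is therefore submultiplicative. Using $\|\bm Q\|_2\le1$, we obtain
\[
\sigma_{2p}(\bm Q^h)^{2p}\le\prod_{i=1}^{2p}\sigma_i(\bm Q^h)\le\Big(\prod_{i=1}^{2p}\sigma_i(\bm Q)\Big)^h\le4^{-ph}.\qedhere
\]
\end{proof}

\section{Proofs of Results in Section~\ref{sec:level}}

\subsection{Proof of Lemma~\ref{lem:residual}}
\begin{proof}
Composing all rotations in \eqref{eq:givens} gives an orthogonal matrix $\bm O$ of order $m+n$ with
\begin{align}
\begin{bmatrix}\bm0&\bm0\\\bm Z&\bm X\end{bmatrix}=\bm O\begin{bmatrix}\bm U&\bm B\\\bm0&\bm X'\end{bmatrix}.
\label{eq:qr}
\end{align}
The Gram matrices of the last $d$ columns give the first claim. Multiplying \eqref{eq:qr} on the right by $[-\bm T^\top\ \bm I]^\top$ shows that $\bm X-\bm Z\bm T$ has the same norm as the stack of $\bm B-\bm U\bm T$ and $\bm X'$. This gives the second claim.
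\end{proof}

\subsection{Proof of Proposition~\ref{prop:level}}
\begin{proof}
Let $\bm Y\coloneqq\bm Q^h\bm X$, and let $\bm V\in\St(d,2p)$ hold its leading right singular vectors. Neither matrix depends on $\bm\Omega$. Lemmas~\ref{lem:energy} and \ref{lem:decay} give
\[
\|\bm X-\bm Y\|_2\le\tfrac12\sqrt\Delta,\qquad\|\bm Y(\bm I-\bm V\bm V^\top)\|_2\le2^{-h}\sqrt\Delta\le\frac{\sqrt\Delta}{32d}.
\]
The matrix $\bm V^\top\bm\Omega$ is a standard Gaussian of size $2p\times m$, and $\sqrt{2p}=\sqrt m/4$. Apply \eqref{eq:gauss} with $\tau=\sqrt m/4$. With probability at least $1-2e^{-p}$,
\[
\sigma_{2p}(\bm V^\top\bm\Omega)\ge\sqrt m/2,\qquad\|\bm\Omega\|_2\le3\sqrt d.
\]
On this event, set $\bm T\coloneqq(\bm V^\top\bm\Omega)^\dagger\bm V^\top$. Then $\|\bm T\|_2\le1$, $\|\bm I-\bm\Omega\bm T\|_2\le4d$, and $\bm V^\top(\bm I-\bm\Omega\bm T)=\bm0$. Since $\bm Z=\bm Y\bm\Omega$,
\[
\|\bm Y-\bm Z\bm T\|_2=\|\bm Y(\bm I-\bm V\bm V^\top)(\bm I-\bm\Omega\bm T)\|_2\le\tfrac18\sqrt\Delta.
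\]
Thus $\|\bm X-\bm Z\bm T\|_2\le\frac58\sqrt\Delta$, and Lemma~\ref{lem:residual} finishes the proof.
\end{proof}

\section{Proofs of Results in Section~\ref{sec:upper}}

\subsection{Proof of Theorem~\ref{thm:upper}}
\begin{proof}
Let $\bm X_j$ be the input of level $j$, so that $\bm X_0=\bm X$, and let $\bm X_J$ be the last residual stream. Lemma~\ref{lem:residual} shows that every singular value of $\bm X_j$ is nonincreasing in $j$, and that
\[
\bm A-\bm B^\top\bm B=\bm X_J^\top\bm X_J\succeq\bm0.
\]
Let $j_*$ be the first index $j\le J$ with $\Delta_j<\alpha\lambda_{k+1}$, or $j_*=J$ if there is none. In both cases $\Delta_{j_*}\le\xi$.

We show by induction that $\|\bm X_j\|_2^2\le\Delta_j$ for $j\le j_*$. This holds for $j=0$ by Assumption~\ref{as:stream}. For $j<j_*$, we have $\sigma_{k+1}^2(\bm X_j)\le\lambda_{k+1}\le\Delta_j/\alpha$. The stream $\bm X_j$ is determined by $\bm\Omega_0,\ldots,\bm\Omega_{j-1}$, so Proposition~\ref{prop:level} applies conditionally on these matrices and gives $\|\bm X_{j+1}\|_2^2\le\Delta_{j+1}$. The total failure probability is at most $2Je^{-p}$. On the remaining event, $\|\bm X_J\|_2^2\le\|\bm X_{j_*}\|_2^2\le\xi$.

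Finally, every unit vector $\bm u$ orthogonal to the columns of $\widehat{\bm W}$ satisfies $\|\bm X\bm u\|_2^2\le\sigma_{k+1}^2(\bm B)+\xi\le\lambda_{k+1}+\xi$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:angle}}
\begin{proof}
Let $\bm E\coloneqq\bm A-\bm B^\top\bm B$ and $\bm S\coloneqq(\bm W^*_\perp)^\top\widehat{\bm W}$. Let $\widehat{\bm\Lambda}$ be the diagonal matrix of the leading $k$ eigenvalues of $\bm B^\top\bm B$, and $\bar{\bm\Lambda}$ that of $\lambda_{k+1},\ldots,\lambda_d$. Multiplying $(\bm A-\bm E)\widehat{\bm W}=\widehat{\bm W}\widehat{\bm\Lambda}$ by $(\bm W^*_\perp)^\top$ gives
\[
\bm S\widehat{\bm\Lambda}=\bar{\bm\Lambda}\bm S-(\bm W^*_\perp)^\top\bm E\widehat{\bm W}.
\]
Since $\bm0\preceq\bm E\preceq\bm A$ and $\|\bm E\|_2\le\xi$, the last term has norm at most
\[
\|(\bm W^*_\perp)^\top\bm E^{1/2}\|_2\,\|\bm E^{1/2}\|_2\le\sqrt{\lambda_{k+1}\xi}.
\]
Weyl's inequality gives $\widehat{\bm\Lambda}\succeq(\lambda_k-\xi)\bm I$. Therefore $(\lambda_k-\xi-\lambda_{k+1})\|\bm S\|_2\le\sqrt{\lambda_{k+1}\xi}$. With $\xi=\alpha\lambda_{k+1}$, this reads $\sin\theta_k\le\sqrt\alpha/(R-\alpha-1)\le2\sqrt\alpha/R$.
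\end{proof}

\subsection{Proof of Proposition~\ref{prop:bits}}
\begin{proof}
Call a quantity \emph{negligible} if its norm is at most $\rho$ times a fixed power of $nd/\varepsilon$. The parameters $J,h,m,\eta_j$ are bounded by such a power, since $m\le d$ and $\Delta_j>\varepsilon$ for $j<J$. Condition on the actual input $\bm X$ of a level, and assume inductively that $\|\bm X\|_F\le2\sqrt n$. We work on the Gaussian events in the proof of Proposition~\ref{prop:level}, for all levels.

For a given target, \eqref{eq:stage} is an affine map of $\bm W$ with linear part $\bm I-\eta\bm x\bm x^\top/(1+\eta\|\bm x\|_2^2/2)$, which has norm at most one. Rounding errors in the iterate therefore accumulate at most additively. Each stage outputs $\bm Q$ times its input plus a negligible matrix. Since $\|\bm Q\|_2\le1$, the computed $\bm Z$ differs negligibly from $\bm Q^h\bm X\bm\Omega$.

Each rounding of $[\bm U\ \bm B]$ can be pulled back through the preceding rotations without changing its norm. Thus \eqref{eq:qr} holds with a negligible perturbation of its left-hand side. Both claims of Lemma~\ref{lem:residual} then hold up to negligible errors, the second for $\|\bm T\|_2\le1$. In particular, the Frobenius norm of the stream grows only negligibly, which closes the induction. The contraction also persists, because $5/8<2^{-1/2}$ and $\Delta_j>\varepsilon$.

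Set $\widetilde{\bm A}\coloneqq\bm B^\top\bm B+\bm X_J^\top\bm X_J$, which differs negligibly from $\bm A$. The proof of Theorem~\ref{thm:upper} now applies with $\lambda_{k+1}$ and $\xi$ increased by negligible amounts. For large $C$, this gives the two stated bounds.

It remains to bound the stored entries. The blocks $\bm U$ and $\bm B$ are controlled by \eqref{eq:qr}. Up to negligible errors, each iterate is $\eta\sum_{s\le t}\bm x_s\bm e_s^\top$, and the matrix of the $\bm e_s$ has norm at most $\|\bm X\bm\Omega\|_2$. All entries are therefore polynomially bounded multiples of $\rho$.
\end{proof}

\section{Proofs of Results in Section~\ref{sec:lower}}

We first record how small information limits correlation.

\begin{lemma}[From information to correlation]\label{lem:corr}
Suppose that, given $\Theta$, the vector $\bm y$ is uniform on the unit sphere of an $s$-dimensional subspace determined by $\Theta$. If $\widehat{\bm y}$ is a function of $(M,\Theta)$ with $\|\widehat{\bm y}\|_2\le1$, then $\E\langle\widehat{\bm y},\bm y\rangle^2\le4\,(I(\bm y;M\mid\Theta)+1)/s$.
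\end{lemma}

\begin{proof}
For a fixed $\bm u$ with $\|\bm u\|_2\le1$ and a uniform $\bm y$, the even moments of $\sqrt s\langle\bm u,\bm y\rangle$ are at most those of a standard Gaussian. Hence $\E\exp(s\langle\bm u,\bm y\rangle^2/4)\le\sqrt2$. Apply the Donsker--Varadhan formula to the law of $\bm y$ given $(M,\Theta)$, with $f=s\langle\widehat{\bm y},\bm y\rangle^2/4$, and average.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:spectrum}}
\begin{proof}
Condition on $\bm v$ and identify $\bm v^\perp$ with $\R^{D-1}$. The walk can be generated as follows. Let $\bm Y_1$ be uniform in $\St(D-1,q-1)$. Let $\bm G_i\in\R^{(D-1)\times99q}$ and $\bm\Gamma_i\in\R^{(100q-1)\times(q-1)}$ be independent standard Gaussian matrices, and set
\[
\widetilde{\bm G}_i\coloneqq(\bm I-\bm Y_i\bm Y_i^\top)\bm G_i,\qquad
\bm Y_{i+1}\coloneqq\big[\,\bm Y_i\ \ \Polar(\widetilde{\bm G}_i)\,\big]\Polar(\bm\Gamma_i).
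\]
The subspaces $\mathcal V_i=\spn(\bm v,\bm Y_i)$ and $\mathcal F_i=\spn(\bm v,\bm Y_i,\widetilde{\bm G}_i)$ have the law \eqref{eq:walk}. Thus $\bm E=\bm Y\bm Y^\top$ with $\bm Y\coloneqq[\bm Y_1\cdots\bm Y_r]$.

Let $\bm\Gamma_i'$ be the first $q-1$ rows of $\bm\Gamma_i$, and let $\bm G\coloneqq[\bm G_1\cdots\bm G_{r-1}]$. Apply \eqref{eq:gauss} with $\tau=\sqrt q$, conditionally on $\bm Y_i$ where needed, and recall that $rq\le D/10^4$. With probability at least $1-5re^{-q/2}$, we have for all $i$
\begin{gather*}
\|\bm\Gamma_i'\|_2\le3\sqrt q,\qquad\sigma_{\min}(\bm\Gamma_i)\ge7.5\sqrt q,\qquad\|\bm Y_i^\top\bm G_i\|_2\le12\sqrt q\le0.12\sqrt D,\\
\sigma_{\min}(\widetilde{\bm G}_i)\ge\sqrt{D-q}-11\sqrt q\ge0.8\sqrt D,\qquad\|\bm G\|_2\le1.2\sqrt D.
\end{gather*}
Split $\Polar(\bm\Gamma_i)$ into its first $q-1$ rows $\bm P_i$ and the remaining rows $\bm P_i'$. Set $\bm N_i\coloneqq(\widetilde{\bm G}_i^\top\widetilde{\bm G}_i)^{-1/2}\bm P_i'$. Then $\|\bm P_i\|_2\le0.4$, $\|\bm N_i\|_2\le1/(0.8\sqrt D)$, and
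\[
\bm Y_{i+1}=\bm Y_i(\bm P_i-\bm Y_i^\top\bm G_i\bm N_i)+\bm G_i\bm N_i.
\]
The coefficient of $\bm Y_i$ has norm at most $0.55$. Placing these identities side by side, with block diagonal coefficient matrices, gives
\[
\|\bm Y\|_2\le\|\bm Y_1\|_2+0.55\|\bm Y\|_2+1.5.
\]
Hence $\|\bm Y\|_2\le6$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:info}}
\begin{proof}
Let $\sigma$, $\sigma_{\mathcal V}$, and $\nu$ be the uniform laws on the unit sphere of $\R^N$, on the unit sphere of $\mathcal V$, and on $\Gr(N,q)$. Take a bounded Borel function $f$ with $\E_\sigma e^f=1$, and define
\[
g(\mathcal V)\coloneqq\ln\E_{\sigma_{\mathcal V}}e^{qf/N},\qquad
\mathcal K\coloneqq\{t\bm u:\|\bm u\|_2=1,\ 0\le t\le e^{f(\bm u)/N}\}.
\]
In polar coordinates, $\vol_N(\mathcal K)=\omega_N$ and $\vol_q(\mathcal K\cap\mathcal V)=\omega_qe^{g(\mathcal V)}$. Inequality \eqref{eq:bsg} therefore says that $\E_\nu e^{Ng}\le1$.

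Let $P$ be the law of $(\mathcal V,\bm v)$ given a value of $M$. Applying the Donsker--Varadhan formula first within $\mathcal V$ and then on the Grassmannian gives
\[
\frac qN\E_Pf\le\E_P\KL(P_{\bm v\mid\mathcal V}\|\sigma_{\mathcal V})+\E_Pg,
\qquad
N\,\E_Pg\le\KL(P_{\mathcal V}\|\nu).
\]
Combining these and taking the supremum over $f$ yields
\[
\KL(P_{\bm v}\|\sigma)\le\frac Nq\,\E_P\KL(P_{\bm v\mid\mathcal V}\|\sigma_{\mathcal V})+\frac1q\KL(P_{\mathcal V}\|\nu).
\]
Averaging over $M$ proves the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:growth}}
\begin{proof}
Let $\mathcal I_i\coloneqq I(\bm v;M_i\mid\mathcal V_i)$. Then $\mathcal I_1=0$, since $M_1$ is a function of $\mathcal V_1$.

The law of the walk is invariant under $\mathbb O(D)$, which acts transitively on the triples $\bm v\in\mathcal V\subset\mathcal F$ of the given dimensions. Hence, conditionally on $\mathcal F_i$, each of $(\mathcal V_i,\bm v)$ and $(\mathcal V_{i+1},\bm v)$ is distributed as in Lemma~\ref{lem:info}, with $N=100q$. In particular, $I(\bm v;\mathcal F_i\mid\mathcal V_{i+1})=0$.

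The state $M_{i+1}$ is a function of $(M_i,\mathcal V_{i+1})$, and $\mathcal V_{i+1}$ is independent of $M_i$ given $(\bm v,\mathcal F_i)$. Therefore
\begin{align*}
\mathcal I_{i+1}&\le I(\bm v;M_i,\mathcal F_i\mid\mathcal V_{i+1})
=I(\bm v;M_i\mid\mathcal F_i,\mathcal V_{i+1})\\
&\le I(\bm v,\mathcal V_{i+1};M_i\mid\mathcal F_i)
=I(\bm v;M_i\mid\mathcal F_i).
\end{align*}
Apply Lemma~\ref{lem:info} conditionally on $\mathcal F_i$. The entropy of $M_i$ is at most $S$, and $\mathcal F_i$ is independent of $(\bm v,M_i)$ given $\mathcal V_i$. We obtain
\[
\mathcal I_{i+1}\le100\,I(\bm v;M_i\mid\mathcal V_i,\mathcal F_i)+S/q=100\,\mathcal I_i+S/q.
\]
Solving this recursion gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
\begin{proof}
Set $D\coloneqq d-k+1\ge d/2$ and $r\coloneqq\lfloor\ell/10\rfloor$, and run the walk in the first $D$ coordinates. Every estimate below holds once $\ell_0$ is large enough. Since $S\ge1$, we have $d\ge e^{\ell/2}$ and $q\ge d/(4\cdot10^4r)$. The event of Lemma~\ref{lem:spectrum} thus has probability at least $0.99$. Moreover, $100^r\le e^{0.47\ell}$ and $S/d^2=e^{-\ell}$, so
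\begin{align}
\gamma\coloneqq\frac{4(100^rS/q+1)}{q-1}\le e^{-\ell/3}.
\label{eq:gamma}
\end{align}

The stream begins with $r+\beta$ copies of each of the last $k-1$ coordinate vectors. It continues with the $r$ blocks of the walk and ends with $\beta$ copies of a unit vector $\bm u\in\R^D$. We take $\beta=0$ in part i) and $\beta=\lceil37R\rceil$ in part ii). On $\R^D$, the covariance matrix is
\[
\bm A_0\coloneqq r\bm v\bm v^\top+\bm E+\beta\bm u\bm u^\top.
\]
On the event $\|\bm E\|_2\le36$, its norm is at most $r+\beta$, so the spectral ratio of the stream is $\lambda_1(\bm A_0)/\lambda_2(\bm A_0)$. Let $\bm w$ be the leading unit eigenvector of $\bm A_0$. By a dimension count, $\spn(\widehat{\bm W})$ contains a unit vector $\widehat{\bm v}\in\R^D$, which we choose as a function of the output. Then $\cos\theta_k\le|\langle\widehat{\bm v},\bm w\rangle|$.

Condition on the random bits of the algorithm, so that Proposition~\ref{prop:growth} applies. In each part we show that, with probability at least $0.9$ over the stream, both $\|\bm E\|_2\le36$ and the claimed error bound hold. Averaging over the random bits then gives a fixed stream with the required properties.

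\emph{Part i).} If $\|\bm E\|_2\le36$, then $\bm w=\pm\bm v$ and the ratio is at least $r/36\ge\ell/400$. The vector $\widehat{\bm v}$ is a function of $M_r$. Lemma~\ref{lem:corr} with $\Theta=\mathcal V_r$ and Proposition~\ref{prop:growth} give $\E\langle\widehat{\bm v},\bm v\rangle^2\le\gamma$. By \eqref{eq:gamma} and Markov's inequality, $\langle\widehat{\bm v},\bm v\rangle^2\le e^{-\ell/4}$ except with probability $e^{-\ell/12}$.

\emph{Part ii).} Given $(\bm v,\mathcal V_r)$, use fresh randomness to draw $\bm u$ uniformly among the unit vectors of $\mathcal V_r$ with $\langle\bm u,\bm v\rangle=\sqrt{1-1/r}$. Write
\[
\bm v=\sqrt{1-1/r}\;\bm u+r^{-1/2}\bm y.
\]
Given $\Theta\coloneqq(\mathcal V_r,\bm u)$, the vector $\bm y$ is uniform on the unit sphere of $\mathcal V_r\cap\bm u^\perp$. By the chain rule,
\[
I(\bm y;M_r\mid\Theta)\le I(\bm v,\bm u;M_r\mid\mathcal V_r)=I(\bm v;M_r\mid\mathcal V_r).
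\]
Let $\widehat{\bm y}$ be the normalized component of $\widehat{\bm v}$ orthogonal to $\bm u$, or zero if that component vanishes. It is a function of $(M_r,\bm u)$, so Lemma~\ref{lem:corr} gives $\E\langle\widehat{\bm y},\bm y\rangle^2\le\gamma$. Let $\bm\Pi$ be the projector onto $\spn(\bm u,\widehat{\bm v})^\perp$. Except with probability $2\gamma$,
\[
\|\bm\Pi\bm v\|_2^2=\frac{1-\langle\widehat{\bm y},\bm y\rangle^2}{r}\ge\frac1{2r}.
\]

Suppose that this bound holds and that $\|\bm E\|_2\le36$. On $\bm u^\perp$, the quadratic form of $\bm A_0$ is at most $1+36$, while $\lambda_1(\bm A_0)\ge\beta$. The spectral ratio is therefore at least $R$. Next, $\delta\coloneqq\|\bm A_0-(r+\beta)\bm v\bm v^\top\|_2\le36+\beta/\sqrt r$, and
\[
r+\beta-\delta\le\bm w^\top\bm A_0\bm w\le(r+\beta)\langle\bm v,\bm w\rangle^2+\delta.
\]
For large $r$, this implies $|\langle\bm v,\bm w\rangle|\ge0.9$. Applying $\bm\Pi$ to the eigenvector equation removes the term in $\bm u$ and leaves
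\[
\lambda_1(\bm A_0)\,\|\bm\Pi\bm w\|_2=\big\|r\langle\bm v,\bm w\rangle\bm\Pi\bm v+\bm\Pi\bm E\bm w\big\|_2\ge0.9\sqrt{r/2}-36\ge\tfrac12\sqrt r.
\]
Since $\bm\Pi\widehat{\bm v}=\bm0$, we conclude that
\[
\sin^2\theta_k\ge1-\langle\widehat{\bm v},\bm w\rangle^2\ge\|\bm\Pi\bm w\|_2^2\ge\frac r{4(r+\beta)^2}\ge\frac{c\,\ell}{(\ell+R)^2}.\qedhere
\]
\end{proof}

\end{document}
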